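\documentclass[]{amsart}
\usepackage[]{amsmath, amsthm, amsfonts, amssymb}

\newcommand {\C} {{\mathbb C}}
\newcommand {\R} {{\mathbb R}}
\newcommand {\Z} {{\mathbb Z}}
\newcommand {\Q} {{\mathbb Q}}
\newcommand {\K} {{\mathcal K}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{con}{Construction}

\begin{document}

\title{Collapsed K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Compact K\"ahler manifolds of a given dimension, with Ricci curvature
bounded below and diameter bounded above, are shown to have only finitely
many fundamental groups modulo finite normal subgroups. No lower bound on
the volume is assumed. The aspherical ones thus have finitely many homotopy
types. Under the same bounds, the nilpotent groups of the Margulis lemma
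are virtually abelian.
\end{abstract}

\maketitle

Let $\K(n,D)$ denote the class of compact connected K\"ahler manifolds of
complex dimension $n$ with $\Ric\ge -1$ and diameter at most $D$. Its members
may be collapsed, that is, their volume may be arbitrarily small. Riemannian
manifolds satisfying such bounds have finitely many fundamental groups as
long as the volume is bounded below, by a theorem of Anderson \cite{and}.
Nilmanifolds show that the volume bound is needed. Without it, Kapovitch and
Wilking \cite[theorems 6, 7]{kw} proved that short loops generate a virtually
nilpotent group, and that the fundamental group belongs to a finite list after
division by a nilpotent normal subgroup.

A nilmanifold other than a torus is never K\"ahler \cite{bg, h}. More
generally, Arapura \cite{a} showed that the fundamental group of a K\"ahler
solvmanifold is an extension of one lattice by another, with finite monodromy
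and an extension class of finite order. These results do not apply to the
subgroup of Kapovitch and Wilking, which is not known beforehand to come from
a complex submanifold. Moreover, nilpotent K\"ahler groups need not be
virtually abelian \cite{c1, ct}. We will show that a picture much like
Arapura's nevertheless holds throughout $\K(n,D)$. Short loops generate a
virtually \emph{abelian} group (theorem \ref{thm:2}), and the fundamental group
belongs to a finite list after division by a \emph{finite} normal subgroup
(theorem \ref{thm:1}). In particular, the aspherical members of $\K(n,D)$ have
finitely many homotopy types. These statements concern the topological
fundamental group, and we do not assume that it is linear or residually
finite, or that the manifold is projective. Earlier K\"ahler applications of
the Margulis lemma, such as \cite{p, fgsw}, deal with almost nonnegative Ricci
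curvature, where the whole group is virtually abelian.

The key step is lemma \ref{lemma:count}, which says that the fundamental group
cannot collapse once it is divided by the image of the group of a fiber of
Campana's core. We also use the abelianity theorem for special manifolds, from
a recent preprint of OpenAI \cite{o}. Lemma \ref{lemma:count} does not depend
on it. The semisimplicity in lemma \ref{lemma:mono} and the cocycle of lemma
\ref{lemma:split} have been obtained, for a different purpose, by Jiang and Li
\cite{jl}, following work of Claudon \cite{cl} on families of tori. We include
proofs of both.

We begin with some terminology. Let $X$ be a compact connected K\"ahler manifold
of dimension $n$, with K\"ahler form $\omega$, fundamental group $\Gamma$ and
universal cover $\tilde X$. By a fibration of $X$ we mean a meromorphic map $f$
onto a smooth projective variety $B$ which restricts to a proper holomorphic
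submersion $U\to B^\circ$, with connected fibers, between dense Zariski open
sets. Let $F$ be a fiber over $B^\circ$, and put $p=\dim B$, $d=\dim F$. Since
$\pi_1(U)\to\Gamma$ is onto, the image $A$ of $\pi_1(F)$ is normal in $\Gamma$,
and
$$Q=\Gamma/A$$
is a quotient of $\pi_1(B^\circ)$. Let $\hat X\to X$ and
$\hat B^\circ\to B^\circ$ be the resulting $Q$-covers. The preimage of $U$ in
$\hat X$ is $U\times_{B^\circ}\hat B^\circ$.

After modifying $B$ and shrinking $B^\circ$, we can find a neat model
\cite[lemma 1.3]{c2}. This consists of a modification $u:X'\to X$ with $X'$
smooth, which is an isomorphism over $U$, such that $f:X'\to B$ is holomorphic,
$f^{-1}(B^\circ)=U$, the complement $\Sigma=B-B^\circ$ is a divisor with simple
normal crossings, and $u$ contracts every prime divisor whose image in $B$ has
codimension at least two. For a component $\Sigma_i$ of $\Sigma$, let $m_i$ be
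the least multiplicity of a component of $f^*\Sigma_i$ dominating $\Sigma_i$.
Put $\Delta=\sum(1-1/m_i)\Sigma_i$.

A compact K\"ahler manifold is called special if no $\Omega^j$, $j>0$, contains
a line bundle of Iitaka dimension $j$. We need three facts.
\begin{enumerate}
\item[(I)] $X$ has a fibration, called the core, whose very general fiber is
special, and such that either $B$ is a point or $K_B+\Delta$ is big on a neat
model. A connected finite \'etale cover of a special manifold has surjective
Albanese map. See \cite[sections 3, 5]{c2}.
\item[(II)] The fundamental group of a special manifold is virtually abelian
\cite[theorem 1.1]{o}.
\item[(III)] For each $p$ there is an integer $r>0$ with the following property.
If $(B,\Delta)$ is a projective log canonical pair of dimension $p$, the
coefficients of $\Delta$ are of the form $1-1/m$ with $m$ a positive integer, and
$K_B+\Delta$ is big, then $|\lfloor r(K_B+\Delta)\rfloor|$ defines a birational
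map \cite[theorem 1.3]{hmx}.
\end{enumerate}
Unless stated otherwise, $f,A,Q$ and $\hat X$ now refer to the core. The first
lemma is proved by $L^2$ interpolation on a covering space, a method familiar
from \cite{k}. What matters here is that the degree of the tensor is bounded.

\begin{lemma}\label{lemma:tensor}
For some $m$ bounded in terms of $n$, there is a holomorphic section $t$ of
$(\Omega^1_{\hat X})^{\otimes m}$ whose translates under $Q$ are orthonormal in
$L^2$.
\end{lemma}

\begin{proof}
If $p=0$, then $Q$ is trivial and we take $m=0$. Otherwise (III) gives sections
$\sigma_0,\ldots,\sigma_p$ of $\lfloor r(K_B+\Delta)\rfloor$ such that the
functions $w_j=\sigma_j/\sigma_0$, $1\le j\le p$, are algebraically independent.
We regard the $\sigma_j$ as meromorphic $r$-canonical forms.

The pullbacks $f^*\sigma_j$ are holomorphic sections of
$(\Omega_X^p)^{\otimes r}$. By Hartogs' theorem, it suffices to check this along
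the prime divisors of $X'-U$ which are not contracted by $u$. Such a divisor
dominates some $\Sigma_i$, with multiplicity $e\ge m_i$. The pullback of a
holomorphic $p$-form vanishes along it to order at least $e-1$. So the order of
$f^*\sigma_j$ is at least
$$r(e-1)-er(1-1/m_i)=r(e/m_i-1)\ge 0.$$
In particular, $|f^*\sigma_0|^2(1+|w|^2)=\sum|f^*\sigma_j|^2$ is bounded, where
$w=(w_1,\ldots,w_p)$.

Choose a nonempty affine open set $B^*\subseteq B^\circ$ on which $\sigma_0$ has
no zeros and $w:B^*\to\C^p$ is \'etale. Its preimage $\hat B^*$ in
$\hat B^\circ$ is Stein, since it covers a Stein manifold. Give it the Euclidean
metric and measure $d\lambda$ pulled back by $w$. Fix $b\in\hat B^*$. After
subtracting multiples of $\sigma_0$ from the other $\sigma_j$, we have $w(b)=0$.
Let $\chi$ be a smooth function which is $1$ near $b$, and whose support is
compact and contains no other zero of $w$. The weight
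$$\varphi=p\log|w|^2+2\log(1+|w|^2)$$
is strictly plurisubharmonic, and it is smooth near the support of
$\bar\partial\chi$. By H\"ormander's theorem \cite{dem}, there is a solution of
$\bar\partial v=\bar\partial\chi$ with $\int|v|^2e^{-\varphi}d\lambda<\infty$.
Near a zero of $w$, the function $v$ is holomorphic and $e^{-\varphi}$ is not
integrable, so $v$ vanishes at that zero. Thus $h=\chi-v$ is holomorphic,
$h(b)=1$, $h(qb)=0$ for $q\in Q-\{1\}$, and
$$I=\int_{\hat B^*}|h|^2(1+|w|^2)^{-p-2}\,d\lambda<\infty.$$

On the part of $\hat X$ lying over $\hat B^*$, define
$$s=f^*\bigl(h\,dw_1\wedge\dots\wedge dw_p\otimes\sigma_0^{\,p+2}\bigr).$$
This is a holomorphic section of $E=(\Omega^1_{\hat X})^{\otimes m}$, where
$m=p(1+r(p+2))$. The measure $|f^*(dw_1\wedge\dots\wedge dw_p)|^2\,\omega^n$ is a
constant multiple of $f^*d\lambda\wedge\omega^d$. Integrating over the fibers, we
see that $\|s\|^2$ is at most a constant times $I\int_F\omega^d$. Being square
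integrable, $s$ extends holomorphically across the analytic set where it was not
defined. If $x$ is a point over $b$, then $s(x)\ne0$, and $s(qx)=0$ for $q\ne1$.

Let $H$ be the Hilbert space of $L^2$ holomorphic sections of $E$, and define
$$\Psi:H\to\ell^2(Q),\qquad \Psi(\xi)(q)=\langle (q^{-1}\xi)(x),s(x)\rangle.$$
This map is $Q$-equivariant. It is bounded, by the mean value inequality applied
to the disjoint translates of a small ball about $x$. Its image is dense, because
$\Psi(s)$ is a nonzero multiple of the delta function $\delta_1$. So $\Psi^*$ is
injective, and the partial isometry in its polar decomposition is an equivariant
isometric embedding $\ell^2(Q)\to H$. Take $t$ to be the image of $\delta_1$.
\end{proof}

The constants in this proof depend on $X$, but none of them appears in the
conclusion. This is what allows us to deduce a uniform estimate. The next argument
amounts to comparing two bounds for the von Neumann dimension \cite{at} of $H$.

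\begin{lemma}\label{lemma:count}
If $\Ric\ge-1$, then some unit ball in $\hat X$ has volume at most
$C(n)\vol(X)$. If $X\in\K(n,D)$, then for all $x\in\hat X$ and $R>0$,
$$\#\{q\in Q\mid \operatorname{dist}(x,qx)\le R\}\le C(n,D,R).$$
\end{lemma}

\begin{proof}
We keep the above notation, and write $\nu(y)$ for the volume of the unit ball
about $y\in\hat X$. Bochner's formula for a holomorphic section $\xi$ of $E$
involves only the Ricci tensor. It shows that the Laplacian of $|\xi|^2$ is at
least $-2m|\xi|^2$. So $e^{\sqrt{2m}\,\tau}|\xi(y)|^2$ is a subharmonic function of
$(y,\tau)\in\hat X\times\R$. The mean value inequality of Li and Schoen
\cite[theorem 2.1]{ls}, together with the Bishop--Gromov inequality, gives
$$|\xi(y)|^2\le \frac{C_1(n)}{\nu(y)}\,\|\xi\|^2 .$$
Thus for each unit vector $\eta\in E_y$, the functional
$\xi\mapsto\langle\xi(y),\eta\rangle$ on $H$ has squared norm at most
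$C_1(n)/\nu(y)$. Apply Bessel's inequality to the translates of $t$, and sum over an
orthonormal basis of $E_y$. We get
$$\sum_{q\in Q}|t(qy)|^2\le \frac{n^mC_1(n)}{\nu(y)}.$$
The integral of the left side over a fundamental domain is $\|t\|^2=1$. Hence
$\nu(y)\le n^mC_1(n)\vol(X)$ for some $y$, which is the first assertion.

For the second, we can translate $y$ so that it lies within $D$ of $x$. The
Dirichlet domain about $x$ has volume $\vol(X)$ and lies within $D$ of $x$. Its
translates by the elements being counted overlap in sets of measure zero, and lie
within $R+2D$ of $y$. By Bishop--Gromov, their union has volume at most
$C_2(n,D,R)\,\nu(y)$.
\end{proof}

We turn to the group $A$. It is finitely generated, and it is virtually abelian by
(I) and (II). This is our only use of (II). It was known earlier when $\Gamma$ is
linear \cite[section 7]{c2} or $d\le3$ \cite{cc}.

Let $A_1$ be the set of elements of $A$ whose centralizer in $A$ has finite index.
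This is a characteristic subgroup of finite index. Its center has finite index, so
its commutator subgroup is finite by Schur's theorem. Therefore the torsion elements
of $A_1$ form a finite subgroup $T$, and $\Lambda=A_1/T$ is free abelian. The group
$\Gamma$ acts by conjugation on $\Lambda$ and on
$$V=\Lambda\otimes\R.$$
An element of $A$ which acts trivially on $\Lambda$ has at most $|T|$ conjugates
under $A_1$, so it lies in $A_1$. Thus the finite group $A/A_1$ acts faithfully on
$\Lambda$. Let $\Gamma_1$ be the kernel of the action of $\Gamma$ on
$\Lambda/3\Lambda$. By Minkowski's lemma, $A\cap\Gamma_1=A_1$.

The finite cover $X_1=\tilde X/\Gamma_1$ inherits a fibration by Stein factorization.
Its fiber $F_1$ is a connected finite \'etale cover of $F$, and the image of
$\pi_1(F_1)$ in $\Gamma_1$ is $A_1$. We may take $F$ to be special. Then (I) gives
\begin{equation}\label{eq:rank}
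\dim V\le b_1(F_1)\le 2n,\qquad [A:A_1]\le[\Gamma:\Gamma_1]\le 3^{4n^2}.
\end{equation}

Fix a point $\tilde x\in\tilde X$, and put
$|\gamma|=\operatorname{dist}(\tilde x,\gamma\tilde x)$ for $\gamma\in\Gamma$. The idea
of bounding monodromy by means of the Schwarz lemma is taken from Deligne \cite{del}.

\begin{lemma}\label{lemma:mono}
$V$ is a semisimple $\Gamma$-module. If $\Ric\ge-1$, then the eigenvalues of any
$\gamma\in\Gamma$ on $V$ have absolute value at most $e^{C(n)|\gamma|}$.
\end{lemma}

\begin{proof}
Semisimplicity can be checked on a subgroup of finite index. So can the bound, since
$|\gamma^j|\le j|\gamma|$. We therefore replace $X$ and its core by $X_1$ and the above
fibration. Then $A=A_1$ and $b_1(F)\le2n$. We can assume that $V\ne0$.

The local system $R^1f_*\R$ on the quasiprojective variety $B^\circ$ is a variation of
Hodge structure of weight one, polarized by
$\int_F\alpha\wedge\beta\wedge\omega^{d-1}$. Its complexification is semisimple, and the
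isotypic components are subvariations \cite[1.12, 1.13]{del}. Let
$W\subseteq H^1(F,\R)$ be the space of invariants of the normal subgroup
$\ker[\pi_1(B^\circ)\to Q]$. Then $W\otimes\C$ is a sum of isotypic components. So $W$ is
a semisimple $Q$-module, and it underlies a polarized real subvariation. The dual
$V^*=\Hom(A,\R)$ is a submodule of $W$. This proves the first statement.

The local system $W$ becomes trivial on the preimage $\tilde U\subseteq\tilde X$ of $U$.
We obtain a $\Gamma$-equivariant holomorphic period map from $\tilde U$ to the Siegel
space $\mathfrak S$ of $W$. Realize $\mathfrak S$ as a bounded convex domain. By Riemann's
extension theorem, the map extends to a holomorphic map $\Phi$ from $\tilde X$ to the
closure of $\mathfrak S$. The image cannot meet the boundary, as we see by applying the
maximum principle to the real linear function defining a supporting hyperplane.

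Now $\tilde X$ is a complete K\"ahler manifold with $\Ric\ge-1$. Since $\dim W\le 2n$, the
holomorphic sectional curvature of the Bergman metric of $\mathfrak S$ is bounded above by
a negative constant depending only on $n$. By the Schwarz lemma of Yau and Royden
\cite{r}, $\Phi$ is Lipschitz with a constant depending only on $n$. Each point of
$\mathfrak S$ defines a Hodge norm on $W$, and the norms at two points a distance $\rho$
apart differ by a factor of at most $e^{C'(n)\rho}$. Comparing $\Phi(\tilde x)$ with
$\Phi(\gamma\tilde x)=\gamma\Phi(\tilde x)$, we find that $\gamma$ and $\gamma^{-1}$ have
operator norm at most $e^{C(n)|\gamma|}$ on $W$, for the Hodge norm at $\Phi(\tilde x)$. The
bound on $V$ follows.
\end{proof}

\begin{lemma}\label{lemma:split}
There is a cocycle $c:\Gamma\to V$ whose restriction to $A_1$ is the natural map
$A_1\to\Lambda\subset V$.
\end{lemma}

\begin{proof}
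We claim that for any fibration of a compact K\"ahler manifold, and any finite dimensional
real $Q$-module $M$, the map $H^2(Q,M)\to H^2(\Gamma,M)$ is injective. Granting this, apply
it to $X_1$ with $M=V$. The five term exact sequence shows that
$$H^1(\Gamma_1,V)\to\Hom(A_1,V)^{\Gamma_1}$$
is onto. The natural map $A_1\to V$ is $\Gamma$-equivariant. So by averaging over
$\Gamma/\Gamma_1$, we can lift it to $H^1(\Gamma_1,V)^{\Gamma}=H^1(\Gamma,V)$. Coboundaries
vanish on $A_1$, so any cocycle representing this lift will do.

To prove the claim, take a neat model. Let $B'$ be the complement in $B$ of the singular
locus of $\Sigma$, and let $Y=f^{-1}(B')\subseteq X'$. The divisorial components of $X'-Y$
are contracted by $u$. So there is an analytic set $Z\subset X$ of codimension at least two
such that $u$ identifies $X-Z$ with a Zariski open subset of $Y$. The map
$\pi_1(X-Z)\to\pi_1(Y)$ is onto, and its composition with $u_*$ is an isomorphism. Thus
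$\pi_1(Y)=\Gamma$. Let $\hat Y\to Y$ be the $Q$-cover, so that $\pi_1(\hat Y)=A$.

Let $O\subset B'$ be a small polydisk in which $\Sigma$ is given by $y_1=0$, and let
$\mu\in Q$ be the image of a generator of $\pi_1(O-\Sigma)$. A small loop around a component
of $f^{-1}(\Sigma\cap O)$ is trivial in $Y$, and it maps to a positive power of this
generator. So $\mu$ has finite order $e$. The set $f^{-1}(O)$ is connected, and its
fundamental group is a quotient of that of $f^{-1}(O-\Sigma)$, so its image in $Q$ is
generated by $\mu$. It follows that the components of $\hat Y$ over $O$ are $e$-sheeted covers
of $f^{-1}(O)$, and that they correspond bijectively to the components of $\hat B^\circ$ over
$O-\Sigma$. Complete each of the latter to a polydisk, using the coordinate $y_1^{1/e}$. This
produces a connected complex manifold $\hat B\supseteq\hat B^\circ$ on which $Q$ acts
properly. By Riemann's extension theorem, $f$ lifts to a proper equivariant holomorphic map
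$\hat f:\hat Y\to\hat B$.

Write $\omega$ also for its pullback to $\hat Y$. The map
$$\beta\mapsto\hat f_*(\beta\wedge\omega^d)$$
from forms on $\hat Y$ to currents on $\hat B$ commutes with the exterior derivative and with
$Q$. It sends $\hat f^*\alpha$ to $(\int_F\omega^d)\,\alpha$. Since the action is proper, the
equivariant cohomology $H_Q^*(\hat B,M)$ can be computed with either invariant $M$-valued
forms or invariant $M$-valued currents. Therefore the pullbacks
$$H^1(\hat B,\R)\to H^1(\hat Y,\R),\qquad
H^2_Q(\hat B,M)\to H^2_Q(\hat Y,M)=H^2(Y,M)$$
are injective. The first is also zero, because $\pi_1(\hat Y)=A$ is generated by loops in a
fiber. So $H^1(\hat B,\R)=0$, and the spectral sequence
$$H^i(Q,H^j(\hat B,M))\Rightarrow H_Q^{i+j}(\hat B,M)$$
shows that $H^2(Q,M)$ injects into $H^2_Q(\hat B,M)$. Hence it injects into $H^2(Y,M)$. This
map factors through $H^2(\Gamma,M)$, and the claim follows.
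\end{proof}

We can now describe the groups which will make up our list. Conditions (b) and (c) below take
the place of conditions (a) and (d) in \cite[construction 1]{a}.

\begin{con}\label{con:1}
Fix a positive integer $\ell$. Choose
\begin{enumerate}
\item[(a)] a group $P$ presented by at most $\ell$ generators and relators of length at most
three,
\item[(b)] a homomorphism $P\to GL(k,\Z)$, with $k\le\ell$, which is semisimple over $\Q$, and
under which each word of length $j$ has trace of absolute value at most $\ell^{j+1}$,
\item[(c)] a class of finite order in $H^2(P,\Z^k)$.
\end{enumerate}
These data determine an extension
$$0\to\Z^k\to G\to P\to1.$$
We will say that $G$ has complexity at most $\ell$.
\end{con}

\begin{lemma}\label{lemma:finite}
Up to isomorphism, there are finitely many groups of complexity at most $\ell$.
\end{lemma}

\begin{proof}
There are finitely many choices in (a), so fix $P$ and $k$. By a theorem of Procesi, the
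character of a $k$-dimensional representation of $P$ is determined by its values on a fixed
finite set of words; see \cite[section 2]{del}. In (b) these values are bounded integers. A
semisimple representation is determined by its character, so there are finitely many
possibilities over $\Q$. The image of $\Z[P]$ in each is an order in a semisimple algebra. By
the Jordan--Zassenhaus theorem \cite[section 79]{cr}, each contains finitely many isomorphism
classes of invariant lattices. Finally, $H^2(P,\Z^k)$ embeds in the second cohomology of the
finite presentation complex of $P$, with the same coefficients. So it is finitely generated, and
its torsion subgroup is finite.
\end{proof}

\begin{thm}\label{thm:1}
There is an $\ell=\ell(n,D)$ such that the fundamental group of every $X\in\K(n,D)$ has a finite
normal subgroup whose quotient has complexity at most $\ell$. In particular, these quotients
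fall into finitely many isomorphism classes.
\end{thm}

\begin{remark}
The proof gives no bound on the order of the finite subgroup. Since Ricci flat metrics can be
rescaled, such a bound would apply to the finite fundamental groups of all Calabi--Yau manifolds
of dimension $n$. We do not address that question.
\end{remark}

\begin{proof}[Proof of theorem]
Let $S=\{\gamma\in\Gamma\mid |\gamma|<3D\}$. The translates of the open ball of radius $3D/2$
about $\tilde x$ cover $\tilde X$, and $S$ indexes those which meet this ball. By \cite{m},
$\Gamma$ is presented by the generators $S$ together with all relations $s_1s_2=s_3$ that hold
among them. By lemma \ref{lemma:count} and (\ref{eq:rank}), the image of $S$ in $\Gamma/A_1$ has
at most $C(n,D)$ elements.

Let $N$ be the normal subgroup of $\Gamma$ generated by the elements $s^{-1}s'$, where
$s,s'\in S$ have the same image in $\Gamma/A_1$. Then $N\subseteq A_1$. A presentation of
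$P=\Gamma/N$ is obtained from that of $\Gamma$ by identifying the generators which have the same
image. So $P$ satisfies (a) as soon as $\ell\ge C(n,D)$.

The subgroup $T_0=N\cap T$ is finite and normal in $\Gamma$, and $\Lambda_0=N/T_0$ is a
$\Gamma$-invariant subgroup of $\Lambda$. Its rank is at most $2n$. With $G=\Gamma/T_0$, we have
an extension
$$0\to\Lambda_0\to G\to P\to1.$$
By lemma \ref{lemma:mono}, the submodule $V_0=\Lambda_0\otimes\R$ of $V$ is semisimple, and hence
so is $\Lambda_0\otimes\Q$. A word of length $j$ in $P$ lifts to an element $\gamma$ with
$|\gamma|\le3Dj$. By the same lemma, its trace on $\Lambda_0$ has absolute value at most
$2ne^{3C(n)Dj}$. This gives (b), after increasing $\ell$.

As $V$ is semisimple, there is an equivariant projection $V\to V_0$. Composing it with the cocycle
of lemma \ref{lemma:split}, we get a cocycle $\Gamma\to V_0$ which restricts to the natural map on
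$N$. It vanishes on $T_0$, so it descends to a cocycle $c_0:G\to V_0$ extending the inclusion of
$\Lambda_0$. Together with the map $G\to P$, this gives a commutative diagram of groups
$$
\begin{array}{ccccccccc}
0&\to&\Lambda_0&\to&G&\to&P&\to&1\\
 & &\downarrow& &\downarrow& &\|& & \\
0&\to&V_0&\to&V_0\rtimes P&\to&P&\to&1.
\end{array}
$$
Thus the class of the top row maps to zero in $H^2(P,V_0)$. If $L$ is the presentation complex of
$P$, then $H^2(P,\Lambda_0)$ embeds in $H^2(L,\Lambda_0)$, and
$H^2(L,V_0)=H^2(L,\Lambda_0)\otimes\R$. So the class has finite order, which is (c).
\end{proof}

For torsion free groups, we obtain Anderson's theorem with the volume hypothesis removed.

\begin{cor}\label{cor:1}
Only finitely many torsion free groups occur as fundamental groups of members of $\K(n,D)$. The
aspherical members of $\K(n,D)$ have finitely many homotopy types.
\end{cor}

\begin{proof}
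For a torsion free group, the finite subgroup in the theorem is trivial. An aspherical manifold has
a torsion free fundamental group, which determines its homotopy type.
\end{proof}

\begin{cor}
The fundamental groups of the members of $\K(n,D)$ have finitely many quasi-isometry types and
finitely many rational Malcev completions.
\end{cor}

\begin{proof}
Neither invariant changes upon division by a finite normal subgroup.
\end{proof}

Corollary \ref{cor:1} fails for manifolds which are merely complex or symplectic. The products of a
circle with the three dimensional Heisenberg nilmanifolds are both, they are almost flat, and they
have infinitely many fundamental groups. Nor is it enough to know that the group is K\"ahler. Certain
Heisenberg lattices are K\"ahler groups \cite{c1, ct}. The subgroups of finite index in one of them are
again K\"ahler groups, they form infinitely many isomorphism classes, and they are fundamental groups
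of almost flat manifolds of a single dimension.

Lemma \ref{lemma:count} also sharpens the Margulis lemma, and it locates the short loops in terms of
the complex structure.

\begin{thm}\label{thm:2}
There are positive constants $\epsilon$ and $C$, depending only on $n$ and $D$, with the following
property. Let $X\in\K(n,D)$ and $x\in X$, and let $\Gamma_\epsilon\subseteq\pi_1(X,x)$ be generated by
the loops at $x$ of length at most $\epsilon$. Then $\Gamma_\epsilon$ is virtually abelian. Moreover, it
has a subgroup of index at most $C$ which has finite commutator subgroup and lies in the image of the
fundamental group of a general fiber of the core.
\end{thm}

\begin{proof}
Take $\tilde x$ over $x$. By lemma \ref{lemma:count} and (\ref{eq:rank}), there is an integer $C=C(n,D)$
such that the elements with $|\gamma|\le1$ have at most $C$ distinct images in $\Gamma/A_1$. Put
$\epsilon=1/C$. Consider the image of $\Gamma_\epsilon$ in $\Gamma/A_1$, with the word metric given by
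the short loops. Its balls about the identity increase strictly with the radius until they exhaust it. So
if it had more than $C$ elements, then so would the ball of radius $C$. But every element of this ball is
represented by some $\gamma$ with $|\gamma|\le C\epsilon=1$. Therefore $\Gamma_\epsilon\cap A_1$ has
index at most $C$ in $\Gamma_\epsilon$. The group $A_1$ is virtually abelian with finite commutator
subgroup, and the theorem follows.
\end{proof}

Unlike the usual Margulis lemma, this statement has no purely local version. The cusps of a noncompact
complex hyperbolic surface of finite volume contain Heisenberg groups generated by arbitrarily short
loops.

\end{document}
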